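\documentclass[11pt,a4paper,oneside,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mT}{\mathcal{T}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Rm}{Rm}

\title{Parametrizations of manifolds with small Weyl curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

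\begin{document}

\begin{abstract}
We construct quasisymmetric and bi-Lipschitz parametrizations in higher dimensions. We prove that a complete manifold of dimension $n\geq 4$, which is Ahlfors regular and quantitatively connected, is quasisymmetric to $S^n$ or $\R^n$ if its Weyl tensor is small in $L^{n/2}$. Nothing is assumed about the Ricci curvature. If the manifold is noncompact and its scalar curvature is also small in $L^{n/2}$, we show that it is bi-Lipschitz to $\R^n$. We also prove that the graph of a $W^{2,n}$ function on $\R^n$ is locally bi-Lipschitz to $\R^n$, which extends a theorem of Toro to all dimensions. The main tool is a modification of the conformal harmonic coordinates of Lassas, Liimatainen and Salo that works at the critical exponent.
\end{abstract}

\maketitle

\section{Introduction}
This article concerns the \emph{parametrization problem} in dimensions higher than two. The problem asks for geometric conditions under which a space is a quasisymmetric or bi-Lipschitz image of $S^n$ or $\R^n$, with bounds depending only on the conditions. We solve it for Riemannian manifolds whose curvature is small in the scale invariant space $L^{n/2}$. Only the Weyl tensor has to be small in the quasisymmetric problem, and only the Weyl tensor and the scalar curvature in the bi-Lipschitz problem.

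Let $\eta$ be a homeomorphism of $[0,\infty)$. An embedding $\psi$ of metric spaces is \emph{$\eta$-quasisymmetric} if
\[
 d(a,z)\leq t\,d(b,z)\quad\text{implies}\quad d(\psi(a),\psi(z))\leq \eta(t)\,d(\psi(b),\psi(z)).
\]
An embedding of $n$-dimensional Riemannian manifolds is \emph{$K$-quasiconformal} if it is in $W^{1,n}_{loc}$ and $\abs{D\psi}^n\leq K\abs{\det D\psi}$, where $\abs{D\psi}$ is the operator norm.

There are three basic results in dimension two. An Ahlfors $2$-regular and linearly locally connected metric $2$-sphere is quasisymmetric to $S^2$~\cite{BK02}. A complete plane whose Gauss curvature is small in $L^1$ is bi-Lipschitz to $\R^2$~\cite{Fu98,BL03}. The graph of a $W^{2,2}$ function of two variables is locally bi-Lipschitz to $\R^2$~\cite{To94,MS95}. The direct analogue of the first result fails in every higher dimension~\cite{Se96,HW10,PV17}. Isothermal coordinates, a standard tool for such results on surfaces, do not exist in general when $n\geq 3$.

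Lassas and Liimatainen~\cite{LL} studied a substitute for isothermal coordinates, introduced in their work with Salo~\cite{LLS}. Let
\[
 L_g=-\Delta_g+\frac{n-2}{4(n-1)}R(g)
\]
be the conformal Laplacian, where $\Delta_g=\Div\nabla$ and $R(g)$ is the scalar curvature. \emph{Conformal harmonic coordinates} are quotients $f^k/f$ of solutions to $L_gu=0$, with $f>0$. They rest on three observations. The conformal factor can be fixed by a linear equation, because $f^{4/(n-2)}g$ is scalar flat. Quotients of solutions are conformally invariant, and they are harmonic for that metric. The Weyl tensor $W$ becomes elliptic in the resulting gauge. We use these observations to prove versions of the first two results above, under the following assumption.

\begin{Definition}\label{def:regular}
Let $\Lambda\geq 1$. A complete connected $n$-dimensional Riemannian manifold $(M,g)$ without boundary is \emph{$\Lambda$-regular} if for all $x\in M$ and $r>0$:
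\begin{enumerate}
\item $\Lambda^{-1}r^n\leq \Vol B(x,r)\leq \Lambda r^n$, provided that $r\leq \diam M$.
\item Every loop in $B(x,r)$ is contractible in $B(x,\Lambda r)$.
\item Any two points outside $B(x,r)$ can be joined by a path outside $B(x,r/\Lambda)$.
\end{enumerate}
\end{Definition}

Condition (1) is Ahlfors regularity. Conditions (2) and (3) hold in every quasisymmetric image of $S^n$ or $\R^n$, $n\geq 3$. For $U\subset M$ we write
\[
 \norm{W}_U=\Big(\int_U\abs{W}^{n/2}\,dV_g\Big)^{2/n},
\]
which is conformally invariant. Our main result is the following.

\begin{Theorem}\label{thm:global}
Let $n\geq 4$, $\Lambda\geq 1$ and $K>1$. There are $\eps>0$ and $\eta$, depending only on $n$, $\Lambda$ and $K$, with the following property. Let $(M,g)$ be $\Lambda$-regular with $\norm{W}_M\leq\eps$. Put $X=S^n$ if $M$ is compact and $X=\R^n$ otherwise. Then there is an $\eta$-quasisymmetric and $K$-quasiconformal homeomorphism $X\to M$, and $M$ is diffeomorphic to $X$.
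\end{Theorem}

Every closed simply connected manifold is $\Lambda$-regular for some $\Lambda$, so the curvature assumption cannot be dropped. Conformally flat metrics on $\R^n\#(S^1\times S^{n-1})$ and the two-ended Schwarzschild metric show that neither (2) nor (3) can be dropped. Theorem~\ref{thm:global} is derived from a local result, which is a conformal counterpart of a lower bound for the harmonic radius. We denote by $B_r$ the Euclidean ball of radius $r$ about the origin and by $\delta$ the Euclidean metric.

\begin{Theorem}\label{thm:local}
Let $n\geq 4$ and $\Lambda\geq 1$. There are $\eps_0,c,C>0$ and $\eta$, depending only on $n$ and $\Lambda$, with the following property. Let $(M,g)$ be $\Lambda$-regular, let $r\leq\diam M$, and assume that $\norm{W}_{B(x,r)}\leq\eps$, where $0<\eps\leq\eps_0$. Then there is a smooth $\eta$-quasisymmetric embedding $\psi:\ol{B}_1\to B(x,r)$ with
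\[
 \psi(0)=x,\qquad B(x,cr)\subset\psi(B_{1/2}),
\]
and a scalar flat metric $h$ conformal to $\psi^*g$ with
\[
 \norm{h-\delta}_{L^\infty(B_1)}+\norm{\Rm(h)}_{L^{n/2}(B_1)}\leq C\eps .
\]
\end{Theorem}

We then turn to bi-Lipschitz mappings. The scalar curvature is used to control the conformal factor.

\begin{Theorem}\label{thm:bilip}
Let $n\geq 4$ and $\Lambda\geq 1$. There are $\eps_0,C>0$, depending only on $n$ and $\Lambda$, such that every noncompact $\Lambda$-regular manifold with
\[
 \norm{W}_M+\norm{R(g)}_{L^{n/2}(M)}\leq\eps\leq\eps_0
\]
is $(1+C\eps)$-bi-Lipschitz homeomorphic to $\R^n$.
\end{Theorem}

A lemma from the proof of Theorem~\ref{thm:bilip} also settles the problem for graphs. The gradient of a $W^{2,n}$ function may be unbounded, so the obvious parametrization of the graph need not be Lipschitz.

\begin{Theorem}\label{thm:graph}
Let $n\geq 2$ and $u\in W^{2,n}_{loc}(\R^n)$. Every point of the graph of $u$ has a neighborhood in the graph that is bi-Lipschitz homeomorphic to an open subset of $\R^n$. The graph is equipped here with the distance of $\R^{n+1}$.
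\end{Theorem}

\subsection{Comparison with previous literature}
The known parametrization theorems in higher dimensions that are closest to ours assume conformal flatness, or control the full curvature or a coframe. Bonk, Heinonen and Saksman obtained bi-Lipschitz parametrizations of conformally flat metrics on $\R^n$ from conditions on the conformal factor or the $Q$-curvature~\cite{BHS04,BHS08}. Heinonen and Sullivan~\cite{HS02} and Heinonen and Keith~\cite{HKe11} produced coordinates by integrating a given coframe whose exterior derivative is under control. Martino and Rivi\`ere~\cite{MR25} constructed harmonic coordinates in even dimensions for immersions whose second fundamental form is small in $W^{n/2-1,2}$. For $n\geq 4$ this space is strictly smaller than $L^n$, which is the class relevant to Theorem~\ref{thm:graph}. To our knowledge Theorem~\ref{thm:graph} was previously known only for $n=2$.

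The ellipticity of the Weyl tensor was used in~\cite{JLS,LL} to study the regularity and local conformal flatness of a given metric. See also the recent work~\cite{ACR26} on conformal structures of Sobolev class. These results begin with a metric that is continuous in known coordinates. In Theorem~\ref{thm:local} no coordinates are given, and the point is to bound their size from below. In dimension four, Chang, Gursky and Yang~\cite{CGY03} proved a sharp conformal sphere theorem assuming that the Yamabe constant is positive. We make no such assumption.

Several ideas are taken from earlier work. The scalar flat gauge and the quotients of solutions come from~\cite{LL,LLS}. The blow-up argument follows Anderson's estimate of the harmonic radius~\cite{An90}. The modulus argument for quasisymmetry is standard~\cite{HK98}, and so is gluing by mollification~\cite{Ka77}. At the critical exponent, elliptic estimates do not bound the gradients of harmonic functions. We therefore keep the conformal gauge of~\cite{LL} but choose the coordinate functions differently. We integrate a coframe, as in~\cite{HS02}, using Uhlenbeck's gauge~\cite{Uh82} and an estimate of Bourgain and Brezis~\cite{BB07}. The proof of Theorem~\ref{thm:graph} needs only this integration step and not the conformal gauge.

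We do not solve the parametrization problem for general metric spaces. We also leave open the case where $\norm{W}_M$ is bounded but not small, and the analogue of Theorem~\ref{thm:global} for $n=3$. The constants in Theorems~\ref{thm:global}--\ref{thm:bilip} come from compactness arguments and are not explicit.

\subsection{Organization of the paper}
In Section~\ref{sec:charts} we define our charts, estimate them in terms of the Weyl tensor and glue them together. In Section~\ref{sec:qs} we prove Theorems~\ref{thm:local} and~\ref{thm:global}. Section~\ref{sec:bilip} contains the proofs of Theorems~\ref{thm:bilip} and~\ref{thm:graph}. Appendix~\ref{app:formulas} lists formulas, and Appendix~\ref{app:tools} states the results (B1)--(B7) that we quote.

\section{Scalar flat conformal charts}\label{sec:charts}
Metrics are smooth, $n\geq 4$ and $m=(n-2)/2$. In this section $C$ depends only on $n$ unless otherwise stated. We write $\norm{\,\cdot\,}_s$ for the Euclidean $L^s$ norm over the ball under discussion. If $\theta=(\theta^a)$ is an orthonormal coframe, then $\omega$ and $\Omega$ denote its connection and curvature forms.

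\begin{Definition}\label{def:chart}
Let $\kappa>0$. A smooth embedding $\psi:\ol{B}\to M$ of a closed Euclidean $n$-ball is a \emph{$\kappa$-chart} if there is a metric $h$ on $\ol{B}$, conformal to $\psi^*g$ and with $R(h)=0$, that has a smooth orthonormal coframe $\theta$ satisfying
\begin{equation}\label{eq:chart}
 \norm{\theta-dx}_\infty+\norm{\omega}_n+\norm{\Omega}_{n/2}\leq\kappa .
\end{equation}
\end{Definition}

This notion depends only on the conformal class of $g$. It is preserved by translating or dilating $B$ and by passing to a smaller ball. If the coordinate functions were harmonic for $h$, they would be conformal harmonic coordinates~\cite[Section 2]{LL}.

Such charts exist at small scales. Near any point there is a positive solution of $L_gf=0$, see~\cite[Appendix B]{LL}. Put $h=f^{4/(n-2)}g$, and take coordinates and an $h$-orthonormal coframe with $\theta=dx$ at the point. Then all sufficiently small coordinate balls near the point satisfy~\eqref{eq:chart}.

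We first show that small curvature allows us to improve the coordinates.

\begin{Lemma}\label{lem:straight}
There is $\eps_1=\eps_1(n)>0$ with the following property. Let $h$ be a metric on $\ol{B}_1$ with $\norm{h-\delta}_\infty\leq\eps_1$ and $\norm{\Rm(h)}_{n/2}\leq\eps$, where $0<\eps\leq\eps_1$. Then there is a smooth $2$-bi-Lipschitz embedding $\phi:\ol{B}_{1/2}\to B_1$ with $\phi(0)=0$ such that $\phi^*h$ has an orthonormal coframe satisfying~\eqref{eq:chart} with $\kappa=C\eps$.
\end{Lemma}
\begin{proof}
By (B3) there is an orthonormal coframe $\theta$ with $\norm{\omega}_n\leq C\eps$. Thus $\norm{d\theta}_n\leq C\eps$. Lemma~\ref{lem:BB} gives a smooth map $y:B_1\to\R^n$ with $y(0)=0$ and $\abs{dy-\theta}\leq C\eps$. If $\eps_1$ is small, the singular values of $Dy$ lie in $[0.9,1.1]$. Every radial segment in $B_{0.8}$ then has a lift under $y$ that starts at $0$ and has length less than $0.9$. The lifts define a smooth map $\phi:B_{0.8}\to B_1$ with $y\circ\phi=\mathrm{id}$. Both $\phi$ and $y$ are $2$-Lipschitz, as their domains are convex. Since $\phi^*\theta-dx=\phi^*(\theta-dy)$, the coframe $\phi^*\theta$ has the required properties.
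\end{proof}

The derivatives of $h$ are not controlled by~\eqref{eq:chart}. We get elliptic estimates by working with components in the coframe.

\begin{Lemma}\label{lem:divcurl}
Let $h$ and $\theta$ satisfy~\eqref{eq:chart} on a ball $B$, with $\kappa\leq\kappa(n)$ small, and let $B'\Subset B$. Every one-form $\gamma\in W^{1,n/2}(B)$ satisfies
\[
 \norm{\nabla\gamma}_{L^{n/2}(B')}\leq C(B,B')\big(\norm{d\gamma}_{n/2}+\norm{\Div\gamma}_{n/2}+\norm{\gamma}_n\big),
\]
where $\nabla$ and $\Div$ refer to $h$.
\end{Lemma}
\begin{proof}
Write $\gamma=\gamma_a\theta^a$. Let $\chi\in C_c^\infty(B)$ equal $1$ on $B'$, and put $V=(\chi\gamma_a)$. The frame dual to $\theta$ is $e_a=\p_a+O(\kappa)$, and $\nabla_a\gamma_b=e_a(\gamma_b)+O(\abs{\omega}\abs{\gamma})$. Hence the Euclidean curl and divergence of $V$ are bounded by
\[
 C\big(\abs{d\gamma}+\abs{\Div\gamma}+\kappa\abs{\p V}+(\abs{\omega}+\abs{\p\chi})\abs{\gamma}\big).
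\]
By the Calder\'on--Zygmund inequality, $\norm{\p V}_{n/2}$ is bounded by a constant times the $L^{n/2}$ norm of this expression. We absorb the term containing $\kappa$ and use H\"older's inequality.
\end{proof}

The next proposition expresses the ellipticity of the Weyl tensor. It says that a chart of fixed quality can be replaced by one whose quality is measured by $W$ alone.

\begin{Proposition}\label{prop:improve}
There is $\kappa_0=\kappa_0(n)>0$ with the following property. Let $\psi:\ol{B}_1\to M$ be a $\kappa_0$-chart with $\norm{W}_{\psi(B_1)}\leq\eps$, where $0<\eps\leq\kappa_0$. Then there is a smooth $2$-bi-Lipschitz embedding $\phi:\ol{B}_{1/4}\to B_1$ with $\phi(0)=0$ such that $\psi\circ\phi$ is a $C\eps$-chart.
\end{Proposition}
\begin{proof}
Let $h$ and $\theta$ belong to $\psi$. We use the Poincar\'e operator $\mT$ of (B1), and the forms $\mP^a(\xi)$ defined in~\eqref{eq:P}.

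{\bf Step 1.} For a one-form $\xi=\xi_a\theta^a$ write $\mP^a(\xi)=F^a(\xi)-d\xi_a$, where
\[
 F^a(\xi)=P^a-\omega^{ab}\xi_b+\xi_a\xi-\tfrac12\abs{\xi}^2\theta^a .
\]
The operator $\mT$ maps $L^{n/2}$ to $W^{1,n/2}\subset L^n$, and $\norm{P}_{n/2}+\norm{\omega}_n\leq C\kappa_0$. If $\kappa_0$ is small, the contraction principle in $L^n$ gives a solution of
\[
 \xi_a=\mT F^a(\xi),\qquad \xi_a\in W^{1,n/2},\qquad\norm{\xi}_n\leq C\kappa_0 .
\]
Put $\mP^a=\mP^a(\xi)$. Then
\begin{equation}\label{eq:homotopy}
 \mP^a=F^a-d\mT F^a=\mT dF^a=\mT d\mP^a .
\end{equation}

{\bf Step 2.} We show that $\norm{\mP}_{n/2}\leq C\eps$. By~\eqref{eq:curv}, the curvature of the connection $\omega_\xi$ is
\[
 \Omega_\xi^{ab}=\mP^a\wedge dx^b+dx^a\wedge\mP^b+E^{ab},\qquad \norm{E}_{n/2}\leq C(\eps+\kappa_0\norm{\mP}_{n/2}).
\]
The Bianchi identity $d\Omega_\xi=\Omega_\xi\wedge\omega_\xi-\omega_\xi\wedge\Omega_\xi$ holds for $\omega_\xi\in W^{1,n/2}$ by approximation. It gives
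\[
 \norm{d\Omega_\xi}_{n/3}\leq C\kappa_0(\eps+\norm{\mP}_{n/2}).
\]
Since $n\geq 4$, we have $L^{n/3}\subset W^{-1,n/2}$. Therefore
\[
 \norm{d\mP^a\wedge dx^b-d\mP^b\wedge dx^a}_{W^{-1,n/2}}\leq C(\eps+\kappa_0\norm{\mP}_{n/2}).
\]
By Lemma~\ref{lem:algebra}, the same bound holds for each $d\mP^a$. Now~\eqref{eq:homotopy} and (B1) give $\norm{\mP}_{n/2}\leq C(\eps+\kappa_0\norm{\mP}_{n/2})$, and we absorb the last term.

{\bf Step 3.} We correct $\xi$ to the logarithmic derivative of a solution to the conformal Laplace equation. Put $\sigma=\Div\xi+m\abs{\xi}^2$ and $\zeta=\mT d\xi$. As $h$ is scalar flat, \eqref{eq:trace} gives
\[
 \norm{d\xi}_{n/2}+\norm{\sigma}_{n/2}+\norm{\zeta}_n\leq C\eps .
\]
We solve for $v\in W^{1,n}_0(B_1)$ the equation
\begin{equation}\label{eq:gamma}
 \Div\gamma=-\sigma-m\big(2\langle\xi,\gamma\rangle+\abs{\gamma}^2\big),\qquad \gamma=dv-\zeta .
\end{equation}
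By (B4), the inclusion $L^{n/2}\subset W^{-1,n}$ and the contraction principle, there is a solution with $\norm{\gamma}_n\leq C\eps$. Since $\xi-\zeta=d\mT\xi$, we have $\xi+\gamma=du$ for a function $u$ of mean zero. It satisfies
\[
 \Delta_hu+m\abs{du}^2=0,\qquad\norm{du}_n\leq C\kappa_0 .
\]
Put $f=e^{mu}$. By Trudinger's inequality $f\in W^{1,s}$ for all $s<n$, and $\norm{f-1}_2\leq C\kappa_0$. Testing the equation for $u$ with $f$ times a test function shows that $\Delta_hf=0$. Thus $f$ is smooth, and $\abs{f-1}\leq C\kappa_0$ on $\ol{B}_{3/4}$ by local boundedness~\cite[Theorem 8.17]{GT}.

The metric $\tilde h=f^{4/(n-2)}h=e^{2u}h$ is scalar flat on $\ol{B}_{3/4}$. Lemma~\ref{lem:divcurl}, equation~\eqref{eq:gamma} and $d\gamma=-d\xi$ give $\norm{\nabla\gamma}_{L^{n/2}(B_{1/2})}\leq C\eps$. By~\eqref{eq:difference} and~\eqref{eq:curv} we obtain
\[
 \norm{\Rm(\tilde h)}_{L^{n/2}(B_{1/2})}\leq C\eps,\qquad\norm{\tilde h-\delta}_{L^\infty(B_{1/2})}\leq C\kappa_0 .
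\]
Lemma~\ref{lem:straight}, scaled to $B_{1/2}$, completes the proof.
\end{proof}

We fix $\kappa_0$ from now on, so small that $\kappa_0$-charts are $2$-quasiconformal. The rest of the section concerns sequences of $\kappa_k$-charts with $\kappa_k\to0$.

\begin{Lemma}\label{lem:harmonic}
Let $h_k$ be the metrics of $\kappa_k$-charts on a ball $B$, where $\kappa_k\to0$. Let $f_k>0$ be $h_k$-harmonic. Assume that $f_k\to f$ locally uniformly, where $f>0$ is smooth and $f^{4/(n-2)}\delta$ is flat. Then the curvature of $f_k^{4/(n-2)}h_k$ tends to zero in $L^{n/2}_{loc}(B)$.
\end{Lemma}
\begin{proof}
All limits are local. The function $f$ is harmonic for $\delta$, and $h_k\to\delta$ uniformly. By (B4) applied to $f_k-f$, we have $df_k\to df$ in $L^n$. Write $f_k=e^{mu_k}$ and $f=e^{mu}$, and put $\xi_k=(\p_au)\theta_k^a$. By~\eqref{eq:chart}, the components of $\mP(\xi_k)$ converge in $L^{n/2}$ to
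\[
 -\p_a\p_bu+\p_au\,\p_bu-\tfrac12\abs{\p u}^2\delta_{ab}.
\]
This is the Schouten tensor of $e^{2u}\delta$, so it vanishes. The form $\gamma_k=du_k-\xi_k$ tends to zero in $L^n$. By~\eqref{eq:trace} and the equation $\Delta_{h_k}u_k+m\abs{du_k}^2=0$, both $d\gamma_k$ and $\Div\gamma_k$ tend to zero in $L^{n/2}$. Lemma~\ref{lem:divcurl} and~\eqref{eq:difference} show that $\mP(du_k)\to0$ in $L^{n/2}$. The Weyl tensor of $h_k$ also tends to zero in $L^{n/2}$, and the claim follows from~\eqref{eq:curv}.
\end{proof}

\begin{Definition}\label{def:conv}
Let $X$ be a topological manifold with a locally finite atlas $\psi_\alpha:B_1\to U_\alpha\subset X$. For each $\alpha$ and all large $k$ let $\psi_{k,\alpha}:\ol{B}_1\to M_k$ be a $\kappa_k$-chart, where $\kappa_k\to0$. We say that these charts \emph{converge to the atlas} if the following holds.
\begin{enumerate}
\item The spaces $M_k$ and $X$ lie in one metric space, in which $\psi_{k,\alpha}\to\psi_\alpha$ uniformly.
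\item Each compact subset of the domain of $\psi_\beta^{-1}\circ\psi_\alpha$ lies in the domain of $\psi_{k,\beta}^{-1}\circ\psi_{k,\alpha}$ for large $k$, and the latter maps converge to the former uniformly on it.
\end{enumerate}
\end{Definition}

The conformal factor of a transition map is a quotient of two solutions to the conformal Laplace equation. For this reason it converges uniformly.

\begin{Lemma}\label{lem:transition}
In Definition~\ref{def:conv}, the maps $\tau=\psi_\beta^{-1}\circ\psi_\alpha$ are locally M\"obius. The maps $\tau_k=\psi_{k,\beta}^{-1}\circ\psi_{k,\alpha}$ satisfy $\tau_k^*\delta\to\tau^*\delta$ locally uniformly.
\end{Lemma}
\begin{proof}
The maps $\tau_k$ are $K_k$-quasiconformal with $K_k\to1$, so $\tau$ is locally M\"obius by (B6). Let $h_{k,\alpha}$ be the metric of $\psi_{k,\alpha}$, and write
\[
 \tau_k^*h_{k,\beta}=q_k^{4/(n-2)}h_{k,\alpha}.
\]
Both metrics are scalar flat, so $q_k$ is harmonic for $h_{k,\alpha}$. For every small ball $B$,
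\[
 \int_Bq_k^{2n/(n-2)}dx=(1+o(1))\abs{\tau_k(B)}\to\abs{\tau(B)}=\int_B\abs{\det D\tau}\,dx .
\]
By the Harnack and H\"older estimates~\cite[Chapter 8]{GT}, the sequence $q_k$ is precompact for locally uniform convergence. The last formula identifies every limit as $\abs{\det D\tau}^{(n-2)/2n}$. This proves the claim.
\end{proof}

In particular $X$ is a smooth manifold with a flat conformal structure. We next glue the charts when this structure is the standard one.

\begin{Proposition}\label{prop:glue}
In Definition~\ref{def:conv}, assume that $X$ is conformally $S^n$ or $\R^n$. Let $A\subset X$ be compact.
\begin{enumerate}
\item[(a)] For large $k$ there are smooth $K_k$-quasiconformal embeddings $\Psi_k$ of a fixed neighborhood of $A$ into $M_k$, with $K_k\to1$. The maps $\psi_{k,\alpha}^{-1}\circ\Psi_k$ converge locally uniformly to $\psi_\alpha^{-1}$.
\item[(b)] If $X=\R^n$ and $A$ is a closed ball, there are also scalar flat metrics $h_k$ on $A$, conformal to $\Psi_k^*g_k$, with $\norm{h_k-\delta}_\infty+\norm{\Rm(h_k)}_{n/2}\to0$.
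\end{enumerate}
\end{Proposition}
\begin{proof}
{\bf (a)} Let $e$ be the standard metric of $X$. Call a sequence of smooth maps $\tau_k$ \emph{almost identical} on an open subset of $X$ if $\tau_k\to\mathrm{id}$ and $\tau_k^*e\to e$ uniformly on compact subsets. The maps only have to be defined on each compact subset for large $k$. This property is preserved by composition. In conformal coordinates it means that $\tau_k\to\mathrm{id}$ and $\dist(D\tau_k,SO(n))\to0$. The sign of the Jacobian is determined here by the convergence to the identity.

Put $\phi_{k,\alpha}=\psi_{k,\alpha}\circ\psi_\alpha^{-1}$. By Lemma~\ref{lem:transition}, the transition maps of the $\phi_{k,\alpha}$ are almost identical. We prove the following by induction on $j$. If $A\subset U_1\cup\dots\cup U_j$ is compact, there are an open set $V\supset A$ and smooth maps $\Psi_k:V\to M_k$ such that $\phi_{k,\alpha}^{-1}\circ\Psi_k$ is almost identical on $V\cap U_\alpha$ for every $\alpha$.

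For $j=1$ we take $\phi_{k,1}$. For $j>1$, the induction hypothesis gives such maps $\Psi_k'$ on an open set $V'$ with $A\subset V'\cup U_j$. Choose a smooth $t:X\to[0,1]$ with $t=1$ near $A\setminus V'$ and $t=0$ near $A\setminus U_j$. Choose a relatively compact open set $V\supset A$ with
\[
 \ol{V}\cap\supp(1-t)\subset V',\qquad\ol{V}\cap\supp t\subset U_j .
\]
Let $\tau_k=\phi_{k,j}^{-1}\circ\Psi_k'$. We work in the coordinates $\psi_j$, on a compact neighborhood of $\ol{V}\cap\supp t\cap\supp(1-t)$ in $V'\cap U_j$. Choose $s_k\to0$ so that $\norm{\tau_k-\mathrm{id}}_\infty=o(s_k)$ there. Let $a,b$ be smooth functions of $t$ with values in $[0,1]$ such that
\[
 a=0\text{ for }t\leq\tfrac15,\quad a=1\text{ for }t\geq\tfrac25,\quad b=0\text{ for }t\leq\tfrac35,\quad b=1\text{ for }t\geq\tfrac45 .
\]
With a radial mollifier $\mu$, define
\[
 \sigma_k(z)=(1-b(z))\int\tau_k\big(z+s_ka(z)w\big)\mu(w)\,dw+b(z)z .
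\]
Where $t>2/5$, we have $\sigma_k\to\mathrm{id}$ in $C^1$. Where $t<3/5$,
\[
 D\sigma_k(z)=\int D\tau_k\big(z+s_ka(z)w\big)\mu(w)\,dw+O(s_k),
\]
and the distance of this matrix from $SO(n)$ tends to zero uniformly by (B5). Thus $\sigma_k$ is almost identical. We complete the induction by setting $\Psi_k=\Psi_k'$ for $t<1/5$, $\Psi_k=\phi_{k,j}\circ\sigma_k$ for $0<t<1$, and $\Psi_k=\phi_{k,j}$ for $t>4/5$.

Now shrink $V$ slightly. By (B5) the maps $\Psi_k$ are injective on balls of a fixed radius. They also converge uniformly to the inclusion of $V$ in the ambient metric space. Hence they are embeddings for large $k$, and (a) follows.

{\bf (b)} Apply (a) to a closed ball $A'$ that contains $A$ in its interior. Choose $r<1$ so that finitely many of the sets $\psi_\alpha(B_r)$ cover $A'$. Write $\psi_\alpha^*\delta=f_\alpha^{4/(n-2)}\delta$, so that $f_\alpha$ is harmonic. Let $f_{k,\alpha}$ be the $h_{k,\alpha}$-harmonic function in $B_r$ with boundary values $f_\alpha$. By (B4) with $s=2n$, we have $f_{k,\alpha}\to f_\alpha$ uniformly.

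Pull back $f_{k,\alpha}^{4/(n-2)}h_{k,\alpha}$ by $\psi_{k,\alpha}^{-1}\circ\Psi_k$ and call the result $h'_{k,\alpha}$. These metrics are scalar flat, are conformal to $\Psi_k^*g_k$, and converge to $\delta$ locally uniformly. On overlaps they are related by $h'_{k,\beta}=q^{4/(n-2)}h'_{k,\alpha}$, where the quotient $q$ is harmonic and tends to $1$. By (B4), $q\to1$ also in $W^{1,2n}_{loc}$.

Let $\chi_\alpha$ be a fixed smooth partition of unity on $A'$, subordinate to the sets $\psi_\alpha(B_r)$, and put $\bar h_k=\sum\chi_\alpha h'_{k,\alpha}$. Then $\bar h_k\to\delta$ uniformly, and $h'_{k,\alpha}=w_{k,\alpha}^{4/(n-2)}\bar h_k$ with $w_{k,\alpha}\to1$ in $W^{1,2n}_{loc}$. Since $L_{\bar h_k}w_{k,\alpha}=0$, we have
\[
 \frac{n-2}{4(n-1)}R(\bar h_k)=\sum_\alpha\chi_\alpha\big(\Delta\log w_{k,\alpha}+\abs{d\log w_{k,\alpha}}^2\big)=\Div F_k+G_k .
\]
Here $F_k=\sum\chi_\alpha\,d\log w_{k,\alpha}\to0$ in $L^{2n}$ and $G_k\to0$ in $L^n$. The equation $L_{\bar h_k}(1+v_k)=0$ reads
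\[
 \Delta v_k=\Div\big((1+v_k)F_k\big)-\langle F_k,dv_k\rangle+(1+v_k)G_k .
\]
By (B4) and a Neumann series, it has solutions with $v_k\to0$ in $W^{1,2n}_0(A')$, and hence uniformly. They are smooth in the interior.

The metrics $h_k=(1+v_k)^{4/(n-2)}\bar h_k$ are scalar flat and converge uniformly to $\delta$. In the chart $\psi_{k,\alpha}$ they have the form $\tilde f_k^{4/(n-2)}h_{k,\alpha}$, where $\tilde f_k$ is harmonic and tends to $f_\alpha$ locally uniformly. By Lemma~\ref{lem:harmonic}, their curvature tends to zero in $L^{n/2}(A)$.
\end{proof}

\section{Applications to quasisymmetric parametrization}\label{sec:qs}
In this section the manifolds are $\Lambda$-regular and constants depend on $n$ and $\Lambda$. We first show that our charts are quasisymmetric, which makes them a compact family. We then prove Theorems~\ref{thm:local} and~\ref{thm:global}.

\subsection{Quasisymmetry and compactness of charts}
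We call a map into $M$ \emph{small} if the diameter of its image is at most $\frac14\diam M$. This is no restriction if $M$ is noncompact. Since $M$ is geodesic, every embedding $\psi$ of a closed $n$-ball $\ol{B}$ with center $z$ satisfies
\begin{equation}\label{eq:contains}
 \psi(B)\supset B\big(\psi(z),\dist(\psi(z),\psi(\p B))\big).
\end{equation}
If $0<\ell\leq\ell'/2$, the upper volume bound shows that the logarithmic cutoff function $u$, equal to $1$ on $B(x,\ell)$ and to $0$ outside $B(x,\ell')$, satisfies
\begin{equation}\label{eq:cutoff}
 \int_M\abs{\nabla u}^n\,dV_g\leq C\big(\log(\ell'/\ell)\big)^{1-n}.
\end{equation}

\begin{Lemma}\label{lem:qs}
A small smooth $2$-quasiconformal embedding $\psi:\ol{B}_8\to M$ is $\eta_0$-quasisymmetric on $\ol{B}_1$, where $\eta_0$ depends only on $n$ and $\Lambda$.
\end{Lemma}
\begin{proof}
Let $z,a,b\in\ol{B}_1$ with $0<\abs{a-z}\leq\abs{b-z}=r$. Put $\ell=d(\psi(z),\psi(b))$ and $\ell'=d(\psi(z),\psi(a))/\Lambda$. By (B6) it suffices to bound $\ell'/\ell$, and we may assume that $\ell'\geq2\ell$.

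Follow a shortest geodesic from $\psi(z)$ towards $\psi(b)$ until it first meets $\psi(\p B(z,r))$. The preimage of this arc is a continuum $E\subset\ol{B}(z,r)$ of diameter at least $r$. Since $\psi$ is small, there is a point of $M$ whose distance from $\psi(z)$ exceeds $\diam\psi(\ol{B}_8)$. By condition (3) we can join $\psi(a)$ to this point outside $B(\psi(z),\ell')$. Follow that path until it first meets $\psi(\p B(z,2r))$. The preimage is a continuum $F\subset\ol{B}(z,2r)$ of diameter at least $r$.

Let $u$ be as in~\eqref{eq:cutoff} with $x=\psi(z)$. Then $u\circ\psi$ equals $1$ on $E$ and $0$ on $F$. By the Loewner estimate in (B6),
\[
 c\leq\int_{B(z,3r)}\abs{\p(u\circ\psi)}^n\,dx\leq C\big(\log(\ell'/\ell)\big)^{1-n}.\qedhere
\]
\end{proof}

Define the \emph{chart radius} $\varrho(x)\in(0,\infty]$ as the supremum of those $r$ for which there is a small $\kappa_0$-chart $\psi:\ol{B}_8\to M$ with $\psi(0)=x$ and $B(x,r)\subset\psi(B_1)$. By the remarks after Definition~\ref{def:chart}, $\varrho$ has a positive lower bound on each compact set.

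\begin{Lemma}\label{lem:normalize}
Assume that $\varrho(x)>r$ and $\norm{W}_{B(x,r)}\leq\eps$, where $0<\eps\leq\kappa_0$. Then there is an $\eta_1$-quasisymmetric $C\eps$-chart $\psi:\ol{B}_1\to B(x,r)$ with $\psi(0)=x$ and $B(x,c_1r)\subset\psi(B_{1/2})$. Here $\eta_1$ and $c_1>0$ depend only on $n$ and $\Lambda$.
\end{Lemma}
\begin{proof}
Let $\psi_0$ be a chart as in the definition of $\varrho$ with $B(x,r)\subset\psi_0(B_1)$. Choose $t<1$ so that the maximum of $d(\psi_0(\cdot),x)$ on $\ol{B}_t$ is $r/2$. Proposition~\ref{prop:improve}, applied on $\ol{B}_t$, gives a $2$-bi-Lipschitz map $\phi:\ol{B}_{t/4}\to B_t$. Put $\psi(z)=\psi_0(\phi(tz/4))$. This map is quasisymmetric by Lemma~\ref{lem:qs}. The set $\phi(\p B_{t/8})$ lies outside $B_{t/16}$, so $\psi(\p B_{1/2})$ has distance at least $r/(2\eta_0(16))$ from $x$. We conclude by~\eqref{eq:contains}.
\end{proof}

\begin{Proposition}\label{prop:compact}
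Let $(M_k,g_k)$ be $\Lambda$-regular, $y_k\in M_k$ and $\lambda_k\to\infty$. Assume that
\[
 \varrho\geq1/4\text{ on }B(y_k,\lambda_k),\qquad\norm{W}_{B(y_k,\lambda_k)}\to0 .
\]
Then a subsequence of $(M_k,y_k)$ has a pointed Gromov--Hausdorff limit $(X,o)$, and there are charts of $M_k$ that converge to an atlas of $X$. The point $y_k$ is the center of one of these charts. The space $X$ is conformally $S^n$ if it is compact, and conformally $\R^n$ otherwise.
\end{Proposition}
\begin{proof}
{\bf The atlas.} The spaces $M_k$ are uniformly doubling. Thus a subsequence converges, inside a common proper metric space, to a geodesic space $(X,o)$. Let $\{p_\alpha\}$ be a maximal $c_1/20$-separated subset of $X$ with $p_1=o$. Choose $p_{k,\alpha}\in M_k$ with $p_{k,\alpha}\to p_\alpha$ and $p_{k,1}=y_k$. Lemma~\ref{lem:normalize} with $r=1/5$ gives $\kappa_k$-charts $\psi_{k,\alpha}$ centered at $p_{k,\alpha}$, where $\kappa_k\to0$.

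These charts are uniformly quasisymmetric, and the diameters of their images are bounded above and below. Hence the charts and their inverses are equicontinuous. After passing to a subsequence, they converge uniformly to embeddings $\psi_\alpha$. By~\eqref{eq:contains}, the image under $\psi_{k,\alpha}$ of a given ball $B(z,s)\subset B_1$ contains a ball about $\psi_{k,\alpha}(z)$ whose radius does not depend on $k$. It follows that the sets $U_\alpha=\psi_\alpha(B_1)$ are open and that the transition maps converge. The sets $U_\alpha$ cover $X$, since $B(p_\alpha,c_1/5)\subset U_\alpha$. Thus Definition~\ref{def:conv} is satisfied, and $X$ is conformally flat by Lemma~\ref{lem:transition}.

{\bf Simple connectivity.} Approximate a loop in $X$ by loops in $M_k$. By condition (2), these bound discs that stay within a fixed distance of $y_k$. Triangulate the $k$th disc so that the images of the triangles have diameter less than $1/k$. Send the vertices to nearby points of $X$ and the edges to shortest geodesics. For large $k$, the boundary of each triangle is sent into a single $U_\alpha$, where it is contractible. The boundary of the disc is sent to a loop uniformly close to the given one, and hence homotopic to it. Thus $X$ is simply connected.

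Consequently there is a conformal developing map $X\to S^n$~\cite{Ku49}. If $X$ is compact, this map is a covering and hence a diffeomorphism. Assume from now on that $X$ is noncompact.

{\bf Injectivity of the developing map.} Let $u_k$ be the function in~\eqref{eq:cutoff} centered at $y_k$, and let $u$ be the corresponding function on $X$. Then $u_k\circ\psi_{k,\alpha}\to u\circ\psi_\alpha$ uniformly. Only finitely many charts meet the supports, and their images have overlap bounded in terms of $n$ and $\Lambda$. By lower semicontinuity,
\[
 \sum_\alpha\int_{B_1}\abs{\p(u\circ\psi_\alpha)}^n\,dx\leq C\big(\log(\ell'/\ell)\big)^{1-n}.
\]
Letting $\ell'\to\infty$ shows that $X$ is $n$-parabolic. By (B7), the developing map identifies $X$ with $S^n\setminus E$, where $E$ is nonempty, compact and totally disconnected.

{\bf The set $E$ is a point.} Fix $r>0$. Let $V_k$ be the component of $M_k\setminus\ol{B}(y_k,r/2\Lambda)$ that contains $M_k\setminus B(y_k,r)$. It exists by condition (3). The connected open sets $V_k$ and $B(y_k,2r)$ cover $M_k$, and $H_1(M_k)=0$ by condition (2). By the Mayer--Vietoris sequence their intersection is connected. Approximating paths in this intersection by broken geodesics in $X$, we see that any two points at distance $3r/2$ from $o$ can be joined in $X\setminus B(o,r/3\Lambda)$. As $r$ is arbitrary, $X$ has only one end. If $E$ had more than one point, it could be split into two nonempty compact sets, and $X$ would have at least two ends. Thus $X$ is conformally $\R^n$.
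\end{proof}

\subsection{Local and global parametrizations}
We can now bound the chart radius from below.

\begin{Proposition}\label{prop:radius}
There are $\eps_0,c_0>0$, depending only on $n$ and $\Lambda$, such that $\varrho(x)\geq c_0r$ whenever $r\leq\diam M$ and $\norm{W}_{B(x,r)}\leq\eps_0$.
\end{Proposition}
\begin{proof}
Otherwise there are $\Lambda$-regular manifolds $M_k$, points $x_k$ and radii $r_k\leq\diam M_k$ with $\norm{W}_{B(x_k,r_k)}\to0$ and $\varrho(x_k)/r_k\to0$. The numbers
\[
 \nu_k=\inf_{y\in B(x_k,r_k)}\frac{\varrho(y)}{r_k-d(x_k,y)}
\]
are positive and tend to zero. Choose $y_k$ where the quotient is at most $2\nu_k$, and scale the metric so that $\varrho(y_k)=1$. Put $\lambda_k=\frac12(r_k-d(x_k,y_k))$. Then $\lambda_k\geq1/(4\nu_k)\to\infty$, and $\varrho\geq\nu_k\lambda_k\geq1/4$ on $B(y_k,\lambda_k)$. Since $\diam M_k\to\infty$, Proposition~\ref{prop:compact} gives a limit $X$ that is conformally $\R^n$. We may assume that $o=0$.

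Choose $T$ so that the Euclidean ball $B_T$ contains the closed metric ball of radius $3$ about $o$. Apply Proposition~\ref{prop:glue} with $A=\ol{B}_{100T}$. The maps $\psi_{k,1}^{-1}\circ\Psi_k$ are embeddings near $0$ and converge to $\psi_1^{-1}$. Hence there are points $z_k\to0$ with $\Psi_k(z_k)=y_k$. Apply Lemma~\ref{lem:straight} to $h_k$ on $\ol{B}(z_k,64T)$. For large $k$ we obtain a $2$-bi-Lipschitz map $\phi_k$ on $\ol{B}_{32T}$ such that $\phi_k(0)=z_k$ and $\psi=\Psi_k\circ\phi_k$ is a $\kappa_0$-chart.

This chart is small, because its diameter stays bounded. The set $\phi_k(\p B_{4T})$ lies outside $B_T$, so $\psi(\p B_{4T})$ has distance more than $2$ from $y_k$ for large $k$. By~\eqref{eq:contains} we get $\varrho(y_k)\geq2$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
We may assume that $c_0\leq1$ and $\eps_0\leq\kappa_0$ in Proposition~\ref{prop:radius}. Apply Lemma~\ref{lem:normalize} with the radius $c_0r/2$. The map $\psi$ so obtained is a $C\eps$-chart and has all the stated properties.
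\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
{\bf Noncompact case.} Fix $x\in M$, and let $\psi_j$ be the chart of Theorem~\ref{thm:local} for $r=j$. These charts are $K$-quasiconformal if $\eps$ is small. For large $j$ choose $t_j$ so that the maximum of $d(\psi_j(\cdot),x)$ on $\ol{B}_{t_j}$ is $1$. Quasisymmetry gives $cj/2\leq\eta(1/t_j)$, so $t_j\to0$. By (B6), a subsequence of the maps $z\mapsto\psi_j(t_jz)$ converges locally uniformly to an $\eta$-quasisymmetric and $K$-quasiconformal embedding $\R^n\to M$. Its image is open by invariance of domain. It is also closed, because a quasisymmetric embedding of $\R^n$ is proper. Thus the map is onto.

Every compact subset of $M$ lies in one of the smooth open balls $\psi_j(B_1)$. By the Brown--Stallings lemma~\cite{Mi64}, this implies that $M$ is diffeomorphic to $\R^n$.

{\bf Compact case.} By (B6) it suffices to find $\eps$ and $H$ such that $\norm{W}_M\leq\eps$ implies the existence of a $K$-quasiconformal and weakly $H$-quasisymmetric diffeomorphism $S^n\to M$. Suppose that this fails for manifolds $M_k$ with $\eps=1/k$ and $H=k$. Scale them to have diameter $1/c_0$. Then $\varrho\geq1$ everywhere for large $k$, by Proposition~\ref{prop:radius}.

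By Proposition~\ref{prop:compact}, a subsequence has a limit $X$ that is conformally $S^n$. Proposition~\ref{prop:glue} gives smooth embeddings $\Psi_k:S^n\to M_k$ whose dilatations tend to $1$. They are diffeomorphisms, since $M_k$ is connected. They converge uniformly to a homeomorphism $S^n\to X$, so they are small on all spherical caps of some fixed radius. By Lemma~\ref{lem:qs}, they are uniformly quasisymmetric on caps of a smaller fixed radius. The images of two points at a definite distance stay at a definite distance, again by the convergence. Hence the maps $\Psi_k$ are weakly $H$-quasisymmetric for one $H$ and all large $k$. This is a contradiction.
\end{proof}

\section{Bi-Lipschitz parametrizations}\label{sec:bilip}
The estimate in Lemma~\ref{lem:BB} survives a bi-Lipschitz change of coordinates. We can therefore apply it repeatedly along a path of metrics, with no accumulation of errors. The next lemma holds for all $n\geq2$.

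\begin{Lemma}\label{lem:path}
There is $\eps_2=\eps_2(n)>0$ with the following property. Let $\theta_t$, $t\in[0,1]$, be smooth coframes on $\R^n$ that depend continuously on $t$ in the uniform norm and equal $dx$ outside a fixed compact set. Let $g_t=\sum_a\theta_t^a\otimes\theta_t^a$. Assume that $\abs{\theta_0-dx}\leq1/10$ and that
\[
 \norm{d\theta_t}_{L^n(g_t)}\leq\eps\quad\text{for all }t,
\]
where $0<\eps\leq\eps_2$. Then there is a diffeomorphism $y$ of $\R^n$ with $\abs{dy-\theta_1}_{g_1}\leq C\eps$.
\end{Lemma}
\begin{proof}
Let $I$ be the set of $t$ for which there is a diffeomorphism $z$ of $\R^n$ with $\frac14g_t\leq z^*\delta\leq4g_t$. Then $0\in I$. Let $t\in I$. Lemma~\ref{lem:BB}, applied in the coordinates $z$, gives a smooth map $y$ with $\abs{dy-\theta_t}_{g_t}\leq C\eps$, where $C$ depends only on $n$. If $\eps_2$ is small, then $\frac12g_t\leq y^*\delta\leq2g_t$. Thus $y$ is a local isometry from the complete manifold $(\R^n,y^*\delta)$ to $\R^n$, and so it is a diffeomorphism. By uniform continuity in $t$, the same map $y$ shows that $I$ contains all points of $[0,1]$ within a fixed distance of $t$. Hence $I=[0,1]$, and the map $y$ for $t=1$ proves the claim.
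\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bilip}]
We may assume that $\eps>0$. If both norms vanish, the claim follows by letting $\eps\to0$. Fix $x\in M$. Let $\psi:\ol{B}_1\to M$ be the $C\eps$-chart of Theorem~\ref{thm:local} for $r=j$, with metric $h$ and coframe $\theta$. Write $\psi^*g=e^{2u}h$. By~\eqref{eq:scalar},
\[
 \Delta_hu+m\abs{du}^2=V,\qquad V=-\frac{e^{2u}\,R(g)\circ\psi}{2(n-1)},\qquad\norm{V}_{n/2}\leq C\eps .
\]
By (B4) and the contraction principle, the same equation has a solution $v\in W^{1,n}_0(B_1)$ with $\norm{dv}_n\leq C\eps$. As in Step 3 of Proposition~\ref{prop:improve}, the function $w=e^{mv}$ is a weak solution of the linear equation $\Delta_hw=mVw$. It has boundary value $1$, so it is smooth and positive on $\ol{B}_1$.

The function $e^{mu}$ solves the same linear equation. Hence the quotient $q=e^{m(u-v)}$ satisfies
\[
 \Div_h(e^{2mv}\,dq)=0 .
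\]
Extend $v$ by zero. Its BMO norm is at most $C\eps$, so by the John--Nirenberg inequality $e^{2mv}$ is an $A_2$ weight with a uniform constant. Positive solutions of such equations satisfy uniform Harnack and H\"older estimates~\cite{FKS82}. Thus there is $s\in(0,1/2)$, independent of $j$, such that the oscillation of $u-v$ on $B_s$ is at most $\eps$.

Choose $\tilde v\in C_c^\infty(B_1)$ with $\norm{v-\tilde v}_\infty\leq\eps$ and $\norm{d\tilde v}_n\leq C\eps$. Let $\chi\in C_c^\infty(B_1)$ be a fixed cutoff function equal to $1$ on $B_{1/2}$. Define
\[
 \theta'=dx+\chi(\theta-dx),\qquad\theta_t=e^{t\tilde v}\theta' .
\]
By~\eqref{eq:chart} we have $\norm{d\theta'}_n\leq C\eps$. The powers of $e^{t\tilde v}$ cancel in the $L^n(g_t)$ norm of $d\theta_t$, and so
\[
 \norm{d\theta_t}_{L^n(g_t)}\leq C\big(\norm{d\tilde v}_n+\norm{d\theta'}_n\big)\leq C\eps .
\]
Let $y$ be given by Lemma~\ref{lem:path}. After multiplying $y$ by a constant, $y^*\delta$ agrees with $\psi^*g$ on $B_s$ up to a factor $1+C\eps$.

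By quasisymmetry and~\eqref{eq:contains}, $\psi(B_s)$ contains $B(x,c'j)$, where $c'>0$ does not depend on $j$. We have thus found smooth embeddings $y_j:B(x,c'j)\to\R^n$ such that $y_j^*\delta$ agrees with $g$ up to a factor $1+C\eps$. By lifting segments we see that they are $(1+C\eps)$-bi-Lipschitz on $B(x,c'j/10)$. Normalize $y_j(x)=0$. A subsequence converges to a $(1+C\eps)$-bi-Lipschitz embedding $M\to\R^n$. Its image is open and closed, so it is onto.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
{\bf Smooth functions.} Let $u\in C_c^\infty(\R^n)$ with $\norm{D^2u}_n\leq\eps$, where $\eps>0$ is small. Let $F_t(x)=(x,tu(x))$, and let $\nu$ be the upward unit normal of $F_t$. If $E_1,\dots,E_{n+1}$ is the standard basis, then
\[
 e_a=E_a-\frac{\nu_a}{1+\nu_{n+1}}(\nu+E_{n+1}),\qquad a=1,\dots,n,
\]
is an orthonormal tangent frame. We have $\abs{de_a}\leq C\abs{d\nu}$, because $\nu_{n+1}>0$. Put $\theta_t^a=e_a\cdot dF_t$. Then $g_t$ is the induced metric and $\abs{d\theta_t}_{g_t}\leq C\abs{d\nu}_{g_t}$. With $J=(1+t^2\abs{Du}^2)^{1/2}$ we have $\abs{d\nu}_{g_t}\leq\abs{D^2u}/J$ and $dV_{g_t}=J\,dx$. Therefore
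\[
 \int\abs{d\nu}_{g_t}^n\,dV_{g_t}\leq\eps^n,
\]
and Lemma~\ref{lem:path} applies.

Let $G=F_1\circ y^{-1}$. Since $dF_1=\sum e_a\theta_1^a$, in the coordinates $y$ we have
\[
 \p_aG=e_a+O(\eps),\qquad\norm{\p e_a}_n\leq C\eps .
\]
Given two points $b,b'$, let $\bar e$ be the mean of the matrix $(e_a)$ over the ball with diameter $[b,b']$. By the Sobolev--Poincar\'e inequality, the mean of $\abs{DG-\bar e}^{2n}$ over this ball is at most $(C\eps)^{2n}$, and $\bar e$ is within $C\eps$ of a linear isometric embedding. Morrey's inequality gives
\[
 \abs{G(b)-G(b')-\bar e(b-b')}\leq C\eps\abs{b-b'}.
\]
Thus $G$ is a $(1+C\eps)$-bi-Lipschitz map of $\R^n$ onto the graph of $u$.

{\bf Sobolev functions.} Let $u\in W^{2,n}$ have compact support and $\norm{D^2u}_n\leq\eps$. Its mollifications converge uniformly and satisfy the same bound. Normalize their parametrizations so that $0$ is sent to the point above $0$. By the Arzel\`a--Ascoli theorem, a subsequence converges to a bi-Lipschitz map of $\R^n$ onto the graph of $u$.

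Finally let $u\in W^{2,n}_{loc}$ and $x_0\in\R^n$. Let $\chi_r$ be a standard cutoff function supported in $B(x_0,2r)$ and equal to $1$ on $B(x_0,r)$. By the Poincar\'e inequality there is an affine function $l$ with
\[
 \norm{D^2(\chi_r(u-l))}_n\leq C\norm{D^2u}_{L^n(B(x_0,2r))}.
\]
This is at most $\eps$ for small $r$. Over $B(x_0,r)$, the graphs of $u$ and $\chi_r(u-l)$ differ by an invertible affine map of $\R^{n+1}$. The theorem follows.
\end{proof}

\appendix
\section{Formulas for conformal changes of a coframe}\label{app:formulas}
For an orthonormal coframe of a metric $h$, the structure equations are
\[
 d\theta^a=-\omega^{ab}\wedge\theta^b,\qquad\Omega^{ab}=d\omega^{ab}+\omega^{ac}\wedge\omega^{cb}=W^{ab}+P^a\wedge\theta^b+\theta^a\wedge P^b .
\]
Repeated indices are summed. Here $W^{ab}$ are the Weyl forms, and $P^a=P_{ab}\theta^b$ is given by the Schouten tensor, which is symmetric with trace $R(h)/2(n-1)$. For any one-form $\xi=\xi_a\theta^a$ put
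\begin{equation}\label{eq:P}
\begin{split}
 \omega_\xi^{ab}&=\omega^{ab}+\xi_b\theta^a-\xi_a\theta^b,\\
 \mP^a(\xi)&=P^a-(d\xi_a+\omega^{ab}\xi_b)+\xi_a\xi-\tfrac12\abs{\xi}^2\theta^a .
\end{split}
\end{equation}
Substitution in the structure equations shows that the curvature of $\omega_\xi$ is
\begin{equation}\label{eq:curv}
 \Omega_\xi^{ab}=W^{ab}+\mP^a(\xi)\wedge\theta^b+\theta^a\wedge\mP^b(\xi).
\end{equation}
If $\xi=du$, then $\omega_\xi$ is the Levi-Civita connection of $e^{2u}h$ in the coframe $e^u\theta$. From~\eqref{eq:P} we get
\begin{equation}\label{eq:difference}
 \abs{\mP(\xi+\gamma)-\mP(\xi)}\leq C\big(\abs{\nabla\gamma}+\abs{\xi}\abs{\gamma}+\abs{\gamma}^2\big).
\end{equation}
Assume now that $R(h)=0$. The antisymmetric part and the trace of $\mP(\xi)$ give
\begin{equation}\label{eq:trace}
 \abs{d\xi}+\big|\Div\xi+m\abs{\xi}^2\big|\leq C\abs{\mP(\xi)},
\end{equation}
and the scalar curvature of $e^{2u}h$ satisfies
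\begin{equation}\label{eq:scalar}
 e^{2u}R(e^{2u}h)=-2(n-1)\big(\Delta_hu+m\abs{du}^2\big).
\end{equation}
In particular $f^{4/(n-2)}h$ is scalar flat if and only if $\Delta_hf=0$.

\begin{Lemma}\label{lem:algebra}
Let $n\geq4$, and let $S^1,\dots,S^n\in\Lambda^2\R^n$ satisfy $S^a\wedge dx^b=S^b\wedge dx^a$ for all $a,b$. Then all $S^a$ vanish.
\end{Lemma}
\begin{proof}
We do not sum over indices here. Wedging with $dx^a$ gives $S^a\wedge dx^a\wedge dx^b=0$ for all $b$. Since $n\geq4$, the three-form $S^a\wedge dx^a$ vanishes. Thus $S^a=\sum_{c\neq a}s^a_c\,dx^a\wedge dx^c$. The hypothesis now says that $s^a_c+s^b_c=0$ whenever $a,b,c$ are distinct. There are at least three indices different from $c$, so $s^a_c=0$.
\end{proof}

\section{Results from analysis}\label{app:tools}
We use the following known results. Balls are Euclidean.

\smallskip\noindent\textbf{(B1)} \cite{CM10} On a ball there is a linear operator $\mT$, lowering the degree of forms by one, with $d\mT+\mT d=\mathrm{id}$ on forms of positive degree. It is bounded from $W^{j,s}$ to $W^{j+1,s}$ for $j=-1,0$ and $1<s<\infty$.

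\smallskip\noindent\textbf{(B2)} \cite[Theorem 5]{BB07} If $Y$ is a one-form of class $W^{1,n}$ on the torus $\mathbb{T}^n$, $n\geq2$, there is a one-form $\beta$ with $d\beta=dY$ and $\norm{\beta}_\infty\leq C\norm{dY}_n$.

\smallskip\noindent\textbf{(B3)} \cite{Uh82} A smooth $SO(n)$ connection on a closed $n$-ball, whose curvature $\Omega$ is sufficiently small in $L^{n/2}$, has a gauge with $\norm{\omega}_n\leq C\norm{\Omega}_{n/2}$. The gauge transformation may be taken continuous and in $W^{1,n}$. After approximation and enlarging $C$, it may be taken smooth.

\smallskip\noindent\textbf{(B4)} \cite{Me63} Let $2\leq s<\infty$, and let $\norm{h-\delta}_\infty$ be small depending on $n$ and $s$. Then $\Delta_h:W^{1,s}_0(B)\to W^{-1,s}(B)$, understood in the weak sense, has a uniformly bounded inverse. If $\Delta_hf=\Div F$ in $B$ and $B'\Subset B$, then $\norm{df}_{L^s(B')}\leq C(\norm{f}_s+\norm{F}_s)$.

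\smallskip\noindent\textbf{(B5)} \cite{Jo61,FJM02} If $\tau:B\to\R^n$ is smooth and $\dist(D\tau,SO(n))\leq\kappa$, there is $Q\in SO(n)$ such that the mean of $\abs{D\tau-Q}^{2n}$ over $B$ is at most $(C\kappa)^{2n}$. By Morrey's inequality, $\tau$ is then injective on the concentric ball of half the radius if $\kappa$ is small.

\smallskip\noindent\textbf{(B6)} \cite{Va71,He01,IM01} If $K_k$-quasiconformal embeddings converge locally uniformly to an embedding and $K_k\to K$, the limit is $K$-quasiconformal. A $1$-quasiconformal embedding of a domain of $\R^n$ into $\R^n$, $n\geq3$, is M\"obius. If a Lipschitz function on $B_{3r}$ equals $0$ and $1$ on two continua of diameter at least $r$, the integral of $\abs{\p u}^n$ for this function $u$ is at least $c(n)>0$. An embedding is \emph{weakly $H$-quasisymmetric} if it satisfies the quasisymmetry condition for $t=1$ with $\eta(1)=H$. Such an embedding of a connected doubling space into a doubling space is $\eta$-quasisymmetric, where $\eta$ depends only on $H$ and the doubling constants. Normalized $\eta$-quasisymmetric embeddings into a proper space form a compact family.

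\smallskip\noindent\textbf{(B7)} \cite{Zo00,HP04} A Riemannian $n$-manifold is \emph{$n$-parabolic} if every compact subset has zero $n$-capacity. This is a conformally invariant condition. By the Zorich--Gromov theorem, a conformal immersion of a connected $n$-parabolic $n$-manifold into $S^n$, $n\geq3$, is injective, and the omitted set has Hausdorff dimension zero.

\smallskip
We need (B2) in the following form.

\begin{Lemma}\label{lem:BB}
Let $D$ be an open ball in $\R^n$ or all of $\R^n$, $n\geq2$. Let $\alpha$ be a smooth one-form on $D$ with $\norm{d\alpha}_n\leq\eps$, where $\eps>0$. Then there is $y\in C^\infty(D)$ with $\abs{dy-\alpha}\leq C\eps$, where $C$ depends only on $n$.
\end{Lemma}
\begin{proof}
The statement is invariant under dilations. On the unit ball put $Y=\mT d\alpha$, so that $dY=d\alpha$ and $\norm{Y}_{W^{1,n}}\leq C\eps$. Extend $Y$ to a torus containing the ball, and take $\beta$ from (B2). Then $\alpha-\beta$ is closed in the ball. Hence it equals $dy_0$ for a locally Lipschitz function $y_0$, and $\abs{dy_0-\alpha}\leq C\eps$. If $D=\R^n$, we get such a function as a locally uniform limit of solutions on larger and larger balls, normalized to vanish at $0$.

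Let $\chi_i$ be a locally finite smooth partition of unity on $D$ with compact supports. Let $y_i$ be mollifications of $y_0$, and put $y=\sum\chi_iy_i$. Then
\[
 dy-\alpha=\sum_i\chi_i(dy_i-\alpha)+\sum_i(y_i-y_0)\,d\chi_i .
\]
Since $\alpha$ and $y_0$ are continuous, this is bounded by $C\eps$ if each mollification radius is small enough.
\end{proof}

\end{document}
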